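\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakP}{\mathfrak{P}}
\newcommand{\one}{\langle 1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Witt index of a quadratic form over a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre showed that a projective module over a Noetherian ring has a free summand once its rank exceeds the dimension of the ring. We prove the analogue for quadratic forms: if the Witt index of a form over the residue field of each prime exceeds the height of that prime, then the form splits off a hyperbolic plane and is cancellative. The bound is sharp. The ring need not be regular, the form need not be nonsingular, and $2$ need not be invertible. We deduce that $-1$ is a sum of $2^d+1$ squares in every $d$-dimensional real affine algebra without real points. This roughly halves Mah\'e's bound, and is within $1$ of Pfister's bound for fields.
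\end{abstract}

\maketitle

\section{Introduction}

All rings below are commutative, unital and Noetherian. Given a ring $R$, an $R$-module $M$ and $\frakp\in\Spec R$, we write $R(\frakp)$ for the residue field at $\frakp$ and put $M(\frakp):=M\otimes_R R(\frakp)$. Our model is Serre's splitting theorem.

\begin{thm}[\cite{serre}]\label{thm.serre}
If $R$ has Krull dimension $d$, then every finite projective $R$-module of rank $>d$ has a direct summand isomorphic to $R$.
\end{thm}

A \emph{quadratic module} is a finite projective $R$-module $M$ with a quadratic form $q\colon M\to R$. Its polar form is $b(x,y)=q(x+y)-q(x)-q(y)$, and $M$ is \emph{nonsingular} if $b$ identifies $M$ with its dual. Let $\bbH$ be the hyperbolic plane $(R^2,xy)$, and let $\ind M$ be the largest $n$ such that $\bbH^n$ is an orthogonal summand of $M$. Over a field this is the Witt index. Definite forms show that no condition on the rank forces $M$ to contain $\bbH$. The problem of extending Theorem~\ref{thm.serre} to quadratic forms is therefore the following: does $M$ contain $\bbH$ as soon as $\ind M(\frakp)>d$ for all $\frakp$?

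Two cases are known. Roy~\cite{roy} treated stably hyperbolic forms when $2$ is invertible. Wendt~\cite[Theorem 1.1]{wendt} used motivic homotopy theory to treat generically split nonsingular forms on smooth affine varieties over a perfect field of characteristic $\neq2$. The cancellation theorems of Roy~\cite{roy} and Bak~\cite{bak} assume that a large hyperbolic summand is already given over $R$, although they need only the dimension of the maximal spectrum. For the related problem over regular local rings, see~\cite{panin,tursunbaev}. To our knowledge, the general question has remained open. We answer it under a weaker hypothesis, which asks little at primes of small height.

\begin{thm}\label{thm.main}
Let $M$ be a quadratic $R$-module such that
\[ \ind M(\frakp)>\hgt\frakp\qquad\text{for every }\frakp\in\Spec R. \]
\begin{enumerate}
\item[(a)] $M\cong\bbH\perp M'$ for some quadratic module $M'$.
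\item[(b)] If $M\perp N\cong M_1\perp N$ with $N$ nonsingular, then $M\cong M_1$.
\end{enumerate}
\end{thm}

The dependence on the height is what makes our main application possible. The \emph{level} $s(R)$ is the least $n$ such that $-1$ is a sum of $n$ squares in $R$; see the survey~\cite{hoffmann}. Pfister~\cite{pfister} proved that a nonreal field of transcendence degree $d$ over a real closed field has level $\leq 2^d$. Rings behave differently; for instance, every positive integer is the level of a domain~\cite{dlp}. For a $d$-dimensional real affine algebra without real points, Mah\'e~\cite{mahe86,mahe90} obtained the bound $2^{d+1}+d-1$, with slight improvements for small $d$. We know of no better general bound in the literature. It turns out that Pfister's bound survives at the cost of one square.

\begin{thm}\label{thm.level}
Let $A$ be a finitely generated algebra of dimension $d$ over a real closed field $F$, having no $F$-points. Then $s(A)\leq 2^d+1$. If $d\geq3$, then every element of $A$ is a sum of $2^d+1$ squares.
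\end{thm}

Section~\ref{sect.applications} contains the proof, along with further consequences of Theorem~\ref{thm.main}. We make three comments first.

(i) Applying Theorem~\ref{thm.main}(a) repeatedly gives, for every $M$,
\begin{equation}\label{eq.min}
\ind M\ \geq\ \min_{\frakp\in\Spec R}\bigl(\ind M(\frakp)-\hgt\frakp\bigr).
\end{equation}

(ii) Theorem~\ref{thm.main}(a) is sharp in every dimension (Remark~\ref{rem.sharp}). The extra square in Theorem~\ref{thm.level} is needed when $d=1$ (Remark~\ref{rem.curve}). We do not claim that $2^d+1$ is attained when $d\geq 2$.

(iii) The proof uses general position in the spirit of First and Reichstein's extension~\cite{fr} of Forster's theorem~\cite{forster} to algebras, and its induction resembles theirs. They count how much of a local solution has been built, make a good choice at finitely many points meeting all components, and pass to the closed set where this choice fails. Each step trades one unit of dimension for one unit of the count. Here the count is the number of hyperbolic planes. Isotropic vectors cannot be interpolated by the Chinese Remainder Theorem, so we interpolate the parameters of Eichler transformations instead. Patching of this kind is classical (see, e.g., \cite{plumstead}), and Mah\'e also argues by induction on the dimension. Two further observations make the induction close without loss. The count goes up on the \emph{punctured} formal neighborhood of a hypersurface, and a lifting theorem for $M$ implies a transitivity theorem for $\bbH\perp M$.

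\section{Preliminary Lemmas}\label{sect.prelim}

Let $M$ be a quadratic $R$-module, and put
\[ S(M):=\{v\in M : q(v)=0,\ b(v,M)=R\}. \]
A \emph{hyperbolic pair} is a pair $(e,f)$ with $q(e)=q(f)=0$ and $b(e,f)=1$. Every $e\in S(M)$ belongs to one: if $b(e,y)=1$, take $f=y-q(y)e$. A hyperbolic pair gives a decomposition $M=(Re\oplus Rf)\perp M'\cong\bbH\perp M'$. We write $(\alpha,\beta,z)$ for $v=\alpha e+\beta f+z$ with $z\in M'$, so that
\[ q(v)=\alpha\beta+q(z),\qquad b(v,M)=\alpha R+\beta R+b(z,M'). \]
For $u\in M'$, the \emph{Eichler transformations}
\begin{align*}
T_u(\alpha,\beta,z)&=(\alpha-b(z,u)-\beta q(u),\ \beta,\ z+\beta u),\\
T'_u(\alpha,\beta,z)&=(\alpha,\ \beta-b(z,u)-\alpha q(u),\ z+\alpha u)
\end{align*}
are isometries of $M$, with inverses $T_{-u}$ and $T'_{-u}$. Let $E(e,f)$ be the group they generate, and let $E_C(e,f)$ be the corresponding group for $M_C:=M\otimes_RC$, where $C$ is an $R$-algebra. Since parameters can be lifted, $E(e,f)\to E_{R/I}(e,f)$ is onto for every ideal $I$.

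We say that $M$ \emph{satisfies} $(W_k)$ if $\ind M(\frakp)\geq\hgt\frakp+k$ for all $\frakp\in\Spec R$. If $M$ satisfies $(W_1)$, then $\dim R$ is finite, because the rank of $M$ is bounded. The zero ring is given dimension $-1$.

\begin{lem}\label{lem.count}
Suppose $M$ satisfies $(W_k)$, where $k\geq1$.
\begin{enumerate}
\item[(a)] If $M\cong\bbH\perp M'$, then $M'$ satisfies $(W_{k-1})$.
\item[(b)] For every ideal $I$, the $R/I$-module $M/IM$ satisfies $(W_k)$. If $R\neq0$ and $I$ lies in no minimal prime, then $M/IM$ satisfies $(W_{k+1})$ and $\dim R/I<\dim R$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the uniqueness of the Witt decomposition of an arbitrary quadratic form over a field~\cite[\S8]{ekm}. For (b), note that $\hgt(\frakp/I)\leq\hgt\frakp$, with strict inequality if $I$ lies in no minimal prime.
\end{proof}

\begin{lem}\label{lem.hensel}
Suppose $R$ is $I$-adically complete, e.g., $I$ is nilpotent.
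\begin{enumerate}
\item[(a)] Let $v_0\in M$ and $a\in R$ satisfy $b(v_0,M)+I=R$ and $q(v_0)\equiv a\bmod I$. Then there is $v\equiv v_0\bmod IM$ with $q(v)=a$ and $b(v,M)=R$.
\item[(b)] $\ind M\geq\ind M/IM$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As $I$ lies in the Jacobson radical, there is $y$ with $b(v_0,y)=1$. Put $\delta=a-q(v_0)\in I$. By Hensel's Lemma, $t+\delta q(y)t^2=1$ for some $t\in R$. Take $v=v_0+\delta ty$.

(b) Let $(\bar e,\bar f)$ be a hyperbolic pair in $M/IM$. Lift $\bar e$ to $e\in S(M)$ by (a). Lift $\bar f$ to some $y\in M$, and rescale it so that $b(e,y)=1$. Then $(e,y-q(y)e)$ is a hyperbolic pair lifting $(\bar e,\bar f)$. Now repeat in its orthogonal complement.
\end{proof}

\begin{lem}\label{lem.generic}
Suppose $R$ is reduced and $\ind M(\frakp)\geq1$ for all minimal primes $\frakp$. Then $M_g$ contains a hyperbolic pair for some nonzerodivisor $g\in R$.
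\end{lem}

\begin{proof}
The total ring of fractions of $R$ is the product of the finitely many fields $R(\frakp)$ with $\frakp$ minimal. Choose a pair over each of them, and let $g$ be a common denominator.
\end{proof}

The next lemma is a general position statement in the tradition of Forster, and its proof is that of Eisenbud and Evans~\cite{ee}.

\begin{lem}\label{lem.position}
Suppose $M$ satisfies $(W_1)$, and let $z\in M$, $c\in R$. Then there is $u\in M$ such that $b(z+cu,M)\not\subseteq\frakp$ for every prime $\frakp$ not containing $c$.
\end{lem}

\begin{proof}
Let $X=\{\frakp : c\notin\frakp\}$. In the dual module $M^*$, put $\zeta=b(z,-)$ and $L=\{b(cu,-):u\in M\}$. We look for $s_0\in\zeta+L$ and $s_1,\dots,s_j\in L$ such that the dimension $\rho(\frakp)$ of the span of their images in $M^*(\frakp)$ satisfies
\begin{equation}\label{eq.rho}
\rho(\frakp)\geq\min\{j+1,\ 1+\dim R/\frakp\}\qquad\text{for all }\frakp\in X.
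\end{equation}
The lemma is the case $j=0$.

Given $\frakp$, choose a maximal ideal $\frakm\supseteq\frakp$ with $\hgt\frakm\geq\dim R/\frakp$. The rank of $b$ on $M(\frakp)$ is at least its rank on $M(\frakm)$, which is at least $2\hgt\frakm+2$. Hence \eqref{eq.rho} holds if $s_0=\zeta$ and $s_1,\dots,s_j$ generate $L$. It remains to pass from $j\geq1$ to $j-1$. We do so by discarding $s_j$ and replacing $s_i$ with $s_i+a_is_j$ for $0\leq i<j$, with suitable $a_i\in R$.

This lowers $\rho$ by at most $1$, so the new inequality can fail only at primes $\frakp\in X$ with $\rho(\frakp)=1+\dim R/\frakp\leq j$. Call these primes critical. If $\frakp$ is critical and $\frakp'\subsetneq\frakp$, then $\frakp'\in X$ and $\rho(\frakp')>\rho(\frakp)$ by \eqref{eq.rho}. Thus $\frakp$ is a generic point of one of the closed sets $\{\rho\leq k\}$, $k\leq j$. So there are only finitely many critical primes.

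At a critical prime there is a nontrivial relation $\sum_{i=0}^j\lambda_is_i=0$ in $M^*(\frakp)$. The span at $\frakp$ is unchanged provided that
\begin{equation}\label{eq.avoid}
\lambda_j\neq\textstyle\sum_{i<j}\lambda_ia_i\quad\text{in }R(\frakp).
\end{equation}
List the critical primes as $\frakp_1,\dots,\frakp_n$ so that none contains an earlier one, and treat them in turn. If \eqref{eq.avoid} fails at $\frakp_k$, then $\lambda_i\neq0$ for some $i<j$. Adding to $a_i$ an element of $\frakp_1\cdots\frakp_{k-1}\setminus\frakp_k$ achieves \eqref{eq.avoid} at $\frakp_k$ and changes nothing at the earlier primes.
\end{proof}

For the last lemma, let $g\in R$ be a nonzerodivisor. Let $\hat R$ be the $g$-adic completion of $R$, and put $\hat M=M_{\hat R}$ and $B=\hat R[1/g]$. By flatness $g$ is a nonzerodivisor in $\hat R$, so $\hat M\subseteq M_B$.

\begin{lem}\label{lem.patch}
Let $(e,f)$ be a hyperbolic pair in $M_g$, let $w\in M_g$, and let $v\in\hat M$ lie in the orbit $E_B(e,f)w$. Then some $v'\in M$ lies in $E_{R_g}(e,f)w$ and satisfies $v'\equiv v\bmod g\hat M$.
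\end{lem}

\begin{proof}
Topologize $B$ and $M_B$ by taking the subgroups $g^n\hat R$ and $g^n\hat M$ as basic neighborhoods of $0$. Then $B$ is a topological ring and $M_B$ is a topological $B$-module. Since $R/g^nR=\hat R/g^n\hat R$, the image of $R_g$ is dense in $B$. For the same reason, an element of $M_g$ whose image in $M_B$ lies in $\hat M$ belongs to $M$.

Write $v=\sigma w$, where $\sigma$ is a product of Eichler transformations. Express their parameters as $B$-linear combinations of generators of the complement of $e,f$ in $M_g$. The vector $\sigma w$ is a polynomial, hence continuous, function of the finitely many coefficients that occur. Replacing these by sufficiently close elements of $R_g$ gives $v'\in E_{R_g}(e,f)w$ whose image lies in $v+g\hat M\subseteq\hat M$. Hence $v'\in M$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{sect.proof}

We prove that, for each $d\geq-1$, the following statements hold for all rings $R$ of dimension $\leq d$ and all quadratic $R$-modules $M$.
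\begin{enumerate}
\item[$(1_d)$] If $M$ satisfies $(W_1)$, then $S(M)\neq\emptyset$.
\item[$(2_d)$] If $M$ satisfies $(W_1)$, then $S(M)\to S(M/IM)$ is onto for every ideal $I$ of $R$.
\item[$(3_d)$] If $M$ satisfies $(W_2)$ and $(e,f)$ is a hyperbolic pair in $M$, then $E(e,f)$ acts transitively on $S(M)$.
\end{enumerate}

Part (a) of the theorem is $(1_d)$. To deduce (b), observe that under the hypothesis of $(3_d)$ the group $E(e,f)$ is transitive on hyperbolic pairs. Indeed, a given pair can be moved to one of the form $(e_1,f)$. Then $e_1=(1,\beta,z)$, and $T'_{-z}$ fixes $f$ and sends $e_1$ to $e$. Hence any two hyperbolic planes in a module satisfying $(W_2)$ have isometric complements. Now a nonsingular $N$ is an orthogonal summand of some $\bbH^n$, because $N\perp(-N)$ is the hyperbolic module of $N$ \cite[I.4.7]{baeza}. So in (b) we have $M\perp\bbH^n\cong M_1\perp\bbH^n$. As $M\perp\bbH^j$ satisfies $(W_2)$ for all $j\geq1$, the planes can be cancelled one at a time.

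The three statements are trivial for $d=-1$. Let $d\geq0$, assume them for $d-1$, and let $R\neq0$ have dimension $\leq d$. By $(1_{d-1})$ and Lemma~\ref{lem.count}(a), a module satisfying $(W_k)$ over a ring of dimension $<d$ has $\bbH^k$ as a summand.

\medskip\noindent
\emph{Step 1. Suppose $M$ satisfies $(W_1)$, let $g\in R$ be a nonzerodivisor, and let $B=\hat R[1/g]$ as above. Then $\dim B<d$ and $M_B$ satisfies $(W_2)$.}

The primes $\frakP$ of $\hat R$ containing $g$ correspond to the primes of $R$ containing $g$. This correspondence preserves residue fields. It also preserves heights, since corresponding local rings have the same completion. Therefore
\begin{equation}\label{eq.P}
\hgt\frakP\leq d\quad\text{and}\quad\ind\hat M(\frakP)\geq\hgt\frakP+1\qquad\text{whenever }g\in\frakP.
\end{equation}
View a prime of $B$ as a prime $\frakq$ of $\hat R$ not containing $g$, and let $h=\hgt\frakq$. Every maximal ideal of $\hat R$ contains $g$, so $\frakq$ is not maximal and $h<d$. This proves that $\dim B<d$.

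The domain $C=\hat R/\frakq$ is $g$-adically complete, and $C/gC$ is a nonzero quotient of $R/gR$. In particular, $\dim C/gC<d$. Let $\bar\frakP$ be a prime of $C/gC$, with preimage $\frakP$ in $\hat R$. Every prime containing $\frakq+g\hat R$ contains $\frakq$ strictly, so
\[ \hgt\frakP\geq\hgt\bar\frakP+h+1. \]
By \eqref{eq.P}, the module $M_{C/gC}$ satisfies $(W_{h+2})$, and by induction it has $\bbH^{h+2}$ as a summand. Lemma~\ref{lem.hensel}(b) gives $\ind M_C\geq h+2$. The fraction field of $C$ is $B(\frakq)$, so $\ind M_B(\frakq)\geq h+2$, as required.

\medskip\noindent
\emph{Step 2. Proof of $(1_d)$.}

By Lemma~\ref{lem.hensel}, we may assume that $R$ is reduced. Lemma~\ref{lem.generic} provides a nonzerodivisor $g$ and a hyperbolic pair $(e,f)$ in $M_g$. By Lemma~\ref{lem.count}(b) and $(1_{d-1})$, the set $S(M/gM)$ is nonempty. Lemma~\ref{lem.hensel} then gives some $v\in S(\hat M)$.

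By Step 1 we may apply $(3_{d-1})$ over $B$, which shows that $v\in E_B(e,f)f$. Lemma~\ref{lem.patch} yields $v'\in M$ with $v'\in S(M_g)$ and $v'\equiv v\bmod g\hat M$. Then $q(v')=0$, and $b(v',M)$ becomes the unit ideal both in $R_g$ and in $R/gR$. Hence $v'\in S(M)$.

\medskip\noindent
\emph{Step 3. Proof of $(2_d)$.}

Let $\bar v\in S(M/IM)$. By Step 2, $M$ contains a hyperbolic pair $(e,f)$. Let $J$ be the intersection of the minimal primes of $R$ that do not contain $I$, with $J=R$ if there are none. Then $I\cap J$ is nilpotent, and the image of $I$ in $R/J$ lies in no minimal prime. Applying Lemma~\ref{lem.count}(b) twice, we see that $\bar R=R/(I+J)$ has dimension $<d$ and that $M_{\bar R}$ satisfies $(W_2)$.

By $(3_{d-1})$, the image of $\bar v$ in $M_{\bar R}$ equals $\bar\sigma f$ for some $\bar\sigma\in E_{\bar R}(e,f)$. Lift $\bar\sigma$ to $\sigma\in E(e,f)$. Since $\bar v$ and $\sigma f$ agree modulo $I+J$, there is $v_0\in M$ that reduces to $\bar v$ modulo $I$ and to $\sigma f$ modulo $J$. Then $q(v_0)\in I\cap J$. Moreover $b(v_0,M)=R$, because every prime contains $I$ or $J$. Lemma~\ref{lem.hensel}(a), applied to the ideal $I\cap J$, corrects $v_0$ to an element of $S(M)$ lifting $\bar v$.

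\medskip\noindent
\emph{Step 4. Proof of $(3_d)$.}

The complement $M'$ of $e,f$ satisfies $(W_1)$. Let $v=(\alpha,\beta,z)\in S(M)$. We carry $v$ to $f$ by five Eichler transformations, keeping the names $\alpha,\beta,z$ for the current coordinates.

First, apply $T_u$, with $u$ given by Lemma~\ref{lem.position} for $M'$, $z$ and $c=\beta$. Now every prime containing $b(z,M')$ contains $\beta$. Such a prime cannot contain $\alpha$, because $b(v,M)=R$. Thus $\alpha R+b(z,M')=R$.

Second, apply $T'_u$, with $u$ given by Lemma~\ref{lem.position} for $c=\alpha$. The new ideal $b(z,M')$ lies in no prime that avoids $\alpha$, and it is unchanged modulo $\alpha$. Thus $b(z,M')=R$.

Third, since $q(z)=-\alpha\beta$, the image of $z$ lies in $S(M'/\beta M')$. By $(2_d)$, there is $u\in M'$ with $z+\beta u\in S(M')$. After applying $T_u$, we have $z\in S(M')$.

Fourth, complete $z$ to a hyperbolic pair $(z,z^*)$ in $M'$, and apply $T'_u$ with $u=(\beta-1)z^*$. As $q(u)=0$ and $b(z,u)=\beta-1$, this makes $\beta=1$.

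Fifth, apply $T_{-z}$. The result has the form $(\alpha,1,0)$ and is isotropic, so it equals $f$. The induction is complete, and Theorem~\ref{thm.main} follows. \qed

\section{Applications}\label{sect.applications}

When $2$ is invertible, we write $n\one$ for the form $x_1^2+\dots+x_n^2$. We use the following facts from Pfister's theory~\cite[Chapters X and XI]{lam}. The level of a nonreal field $K$ of characteristic $\neq2$ is a power of $2$. If $t$ is a power of $2$ and $s(K)\leq t$, then $t\one\cong t\langle-1\rangle$ over $K$, and consequently
\begin{equation}\label{eq.round}
\ind\bigl((t+m)\one\bigr)\geq m\qquad\text{for }0\leq m\leq t.
\end{equation}

\begin{cor}\label{cor.main}
Let $R$ be a nonzero ring of dimension $d$.
\begin{enumerate}
\item[(a)] If $R$ is a regular domain with fraction field $K$ and $M$ is nonsingular, then $\ind M\geq\ind M_K-d$.
\item[(b)] Suppose $R$ is finitely generated over a $C_i$-field, where $i\geq1$ or $d\geq3$. Then every nonsingular quadratic $R$-module of rank $>2^{d+i}$ splits off a hyperbolic plane.
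\item[(c)] Suppose $2\in R^\times$ and $s:=\sup_\frakp s(R(\frakp))$ is finite. Then
\[ s\ \leq\ s(R)\ \leq\ \max\{s,2d\}+d+1. \]
\end{enumerate}
\end{cor}

Part (a) extends Wendt's theorem to all regular domains and to forms that need not be generically split. Part (b) is a Tsen--Lang theorem for affine algebras. Over an algebraically closed field $k$ of characteristic $\neq2$ it is sharp, as one sees from the anisotropic form $\bigotimes_{j}\langle1,x_j\rangle$ over $k[x_1^{\pm1},\dots,x_d^{\pm1}]$.

\begin{proof}
(a) Over a discrete valuation ring, an isotropic vector of a nonsingular module can be rescaled to be unimodular. So the Witt index over the residue field is at least that over the fraction field. A regular system of parameters of $R_\frakp$ connects $K$ to $R(\frakp)$ by a sequence of such specializations. Hence $\ind M(\frakp)\geq\ind M_K$, and \eqref{eq.min} applies.

(b) Let $h=\hgt\frakp$. The field $R(\frakp)$ has transcendence degree $\leq d-h$, so it is a $C_{d+i-h}$-field by the theorem of Lang and Nagata~\cite[Chapter 5]{pfisterbook}. The anisotropic part of $M(\frakp)$ thus has dimension $\leq2^{d+i-h}$, and
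\[ 2\ind M(\frakp)>2^{d+i}-2^{d+i-h}. \]
The function $h\mapsto2^{d+i}-2^{d+i-h}-2h$ is concave. It vanishes at $h=0$, and our assumption makes it nonnegative at $h=d$. Hence $\ind M(\frakp)>h$.

(c) The first inequality is clear. Let $t$ be the least power of $2$ with $t\geq\max\{s,d+1\}$, so that $t\leq\max\{s,2d\}$. By \eqref{eq.round}, the form $(t+d+1)\one$ satisfies $(W_1)$. It therefore contains $\bbH$, and so represents $-1$.
\end{proof}

The case $d=2$ of Theorem~\ref{thm.level} requires a variant of Step 4. For a quadratic module $N$ over a $\mathbb{Q}$-algebra, put $Q(N):=\{v\in N:q(v)=-1\}$. Such vectors satisfy $b(v,v)=-2$, so Lemma~\ref{lem.hensel}(a) applies to them.

\begin{lem}\label{lem.affine}
Let $C$ be a $\mathbb{Q}$-algebra, and let $(e,f)$ be a hyperbolic pair in a nonsingular $C$-module $N$, with complement $N'$ of positive rank. Suppose that $Q(N')\to Q(N'/\beta N')$ is onto for every nonzerodivisor $\beta\in C$. (For a unit $\beta$, this means that $Q(N')\neq\emptyset$.) Then $Q(N)=E(e,f)(f-e)$.
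\end{lem}

\begin{proof}
Let $v=(\alpha,\beta,z)\in Q(N)$. For each associated prime $\frakp$ of $C$, the polynomial function $u\mapsto\beta-b(z,u)-\alpha q(u)$ on $N'(\frakp)$ is nonzero, because $v$ is nonzero at $\frakp$. A suitable integral combination $u$ of generators of $N'$ is therefore a zero of none of these functions. After applying $T'_u$, we may assume that $\beta$ is a nonzerodivisor.

Since $q(z)\equiv-1\bmod\beta$, the hypothesis allows us to arrange $q(z)=-1$ by applying some $T_u$. Then $\alpha\beta=0$, so $\alpha=0$. Now $T'_{cz}$ replaces $\beta$ by $\beta+2c$, so we can make $\beta=1$. Finally, $T_{-z}$ takes $v$ to $(-1,1,0)=f-e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.level}]
By the Artin--Lang theorem, every residue field of $A$ is nonreal. Pfister's theorem, quoted in the introduction, then gives
\begin{equation}\label{eq.pfister}
s(A(\frakp))\leq2^{d-\hgt\frakp}.
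\end{equation}

\emph{The case $d\geq3$.} Consider $M=(2^d+1)\one$. At a minimal prime, $\ind M(\frakp)\geq1$ by \eqref{eq.pfister}. At any other prime, \eqref{eq.round} with $t=m=2^{d-1}$ gives $\ind M(\frakp)\geq2^{d-1}\geq d+1$. By Theorem~\ref{thm.main}, $M$ contains $\bbH$, and hence represents every element of $A$.

\emph{The case $d\leq1$.} If $d=0$, then $-1$ is a square by Lemma~\ref{lem.hensel}. If $d=1$, then $4\one$ is hyperbolic over every residue field, so there is $x\in S(4\one)$. Following~\cite{dl}, regard $x$ as a Hamilton quaternion over $A$, and choose $y$ such that $x\bar y$ has real part $1$. As $x\bar y$ has norm $0$, we get $s(A)\leq3$.

\emph{The case $d=2$.} We may assume that $A$ is reduced. Let $M=5\one$. By \eqref{eq.pfister} and Lemma~\ref{lem.generic}, there are a nonzerodivisor $g$ and a hyperbolic pair $(e,f)$ in $M_g$. By the previous case and Lemma~\ref{lem.hensel}, $-1$ is a sum of three squares in $\hat A$. In particular, $Q(\hat M)\neq\emptyset$. Put $B=\hat A[1/g]$. If $Q(M_B)=E_B(e,f)(f-e)$, then Lemma~\ref{lem.patch} produces an element of $Q(M)$, and we are done. So it suffices to check the hypothesis of Lemma~\ref{lem.affine} for the rank $3$ complement $N'$ of $e,f$ in $M_B$.

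The ring $B$ is reduced, since $A$ is reduced and excellent~\cite[7.8.3(v)]{ega}. Its residue fields have level $\leq3$, hence $\leq2$. So $M_B$ has index $2$ at every prime, and $N'$ is isotropic at every prime. By \eqref{eq.round} and \eqref{eq.pfister}, the form $6\one$ satisfies $(W_1)$ over $A$. Step 1 of Section~\ref{sect.proof} shows that $\dim B\leq1$ and that $6\one$ satisfies $(W_2)$ over $B$. Thus $N'\perp\one$ is hyperbolic at every height one prime of $B$.

Let $\beta\in B$ be a nonzerodivisor and let $z\in Q(N'/\beta N')$. By Lemma~\ref{lem.generic}, there are a nonzerodivisor $g_1\in\beta B$ and a hyperbolic pair $(e_1,f_1)$ in $N'_{g_1}$. The $g_1$-adic completion $\hat B$ is a finite product of one-dimensional complete local rings. By Lemma~\ref{lem.hensel}, $N'\perp\one$ is hyperbolic over $\hat B$, and there is $\hat y\in Q(N'_{\hat B})$ reducing to $z$ modulo $\beta$. (Lift $z$ on the factors where $\beta$ is not a unit. On the others, use that $N'$ is isotropic over the residue field.)

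The ring $D=\hat B[1/g_1]$ is Artinian, so its nonzerodivisors are units. By Witt cancellation, the complement of $e_1,f_1$ in $N'_D$ is isometric to $\langle-1\rangle$ over each residue field of $D$. By Lemma~\ref{lem.hensel}, it represents $-1$ over $D$. Lemma~\ref{lem.affine}, applied to $N'_D$, gives $\hat y\in E_D(e_1,f_1)(f_1-e_1)$. Lemma~\ref{lem.patch}, applied to $B$ and $g_1$, now yields $y\in Q(N')$ congruent to $\hat y$ modulo $g_1$. This $y$ lifts $z$, as required.
\end{proof}

\begin{remark}\label{rem.sharp}
The inequality in Theorem~\ref{thm.main}(a) cannot be relaxed. Let $d\geq1$, and let $R$ and $L$ be the even and odd parts of $\mathbb{R}[x_0,\dots,x_d]/(\sum x_i^2-1)$. Then $\dim R=d$, and $L$ is an invertible $R$-module with the nonsingular form $l\mapsto l^2$. The module $M=L^d\perp(-L^d)$ has $\ind M(\frakp)=d$ for all $\frakp$. An element of $S(M)$ would be a pair of odd maps $x,y\colon S^d\to\mathbb{R}^d$ with $|x|=|y|$ and no common zero. Then $x$ would vanish nowhere, contrary to the Borsuk--Ulam theorem.
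\end{remark}

\begin{remark}\label{rem.curve}
Pfister's bound $2^d$ itself fails for rings when $d=1$. Let $X$ be the real curve $x^4+y^4+z^4=0$. The map $P\mapsto[P-\bar P]$ from $X(\mathbb{C})$ to its Jacobian is continuous. It is nonconstant, being locally the difference of a nonconstant holomorphic map and an antiholomorphic one. So it takes a non-torsion value at some point $P$. Let $A$ be the coordinate ring of $X\setminus\{P,\bar P\}$. All units of $A\otimes_{\mathbb{R}}\mathbb{C}$ are constant. An equation $-1=(a+ia')(a-ia')$ with $a,a'\in A$ would thus force $a,a'\in\mathbb{R}$, which is absurd. Hence $s(A)=3$.

For large $d$, Corollary~\ref{cor.main}(c) shows that any further improvement of Theorem~\ref{thm.level} is, up to a term linear in $d$, a question about fields alone.
\end{remark}

\end{document}
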